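# Linear Response and Second Variation in Optimal Transport with Arbitrary Target Measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the solution of the quadratic optimal transport problem is differentiable with respect to its data in situations where no regularity theory is available. The source has a continuous density, bounded above and away from zero, on a bounded convex domain. The target is an arbitrary compactly supported probability measure. Under joint perturbations of both marginals and of the cost, the potentials are Fréchet differentiable in $L^1$, the transport map is differentiable in the weak-$\star$ topology of measures, and the optimal value has a second-order expansion. For merely measurable densities that are bounded above and away from zero on convex domains, the map is Fréchet differentiable in $L^1$. The proof adapts the method of Christof and Wachsmuth for variational inequalities. Its main new ingredient is a density theorem for the energy space of an arbitrary Lipschitz convex function.

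**MSC:** 49Q22, 49K40, 35J96, 90C31

## 1 Introduction

We investigate how the solution of the transport problem

$$\text{Maximize}\quad \int \big(x\cdot y+b(x,y)\big)\,d\pi\qquad\text{w.r.t. }\pi\in\Pi\big((1+g)\rho,\,(1+h)\mu\big)\tag{1.1}$$

depends on the parameter $q=(g,h,b)$ near $q=0$. Here $\rho$ is a probability density on a convex domain $\Omega\subset\mathbb R^d$, $\mu$ is a probability measure, and $\Pi$ denotes the set of couplings. The functions $g$ and $h$ reweight the marginals and $b$ perturbs the cost. The choice $b(x,y)=x\cdot\theta(y)$ moves the target along a vector field $\theta$. The hypotheses are listed in Section 2.

For $q=0$, the solution is the Brenier map $T=\nabla\phi$ [Brenier 1991]. Formally, its derivative with respect to $q$, the *linear response*, solves a linearized Monge–Ampère equation with coefficient matrix $(D^2\phi)^{-1}$.

This calculation has been justified in two regimes. If the data are so regular that $\phi$ solves the Monge–Ampère equation classically, then the implicit function theorem applies. See [González-Sanz and Sheng 2024], the recent work [Caja-Lopez et al. 2026], which also treats the second variation of the Wasserstein distance, and [Peyré et al. 2026] for perturbations of the cost. If $\mu$ has finite support, then the dual problem is finite-dimensional and can be differentiated directly [Kitagawa et al. 2019; de Gournay et al. 2019].

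Outside these regimes, the general results known to us give bounds rather than derivatives. [Loeper 2005] estimates time derivatives of Brenier maps in spaces of measures. [Delalande and Mérigot 2023] prove stability for arbitrary targets, including a Lipschitz estimate for dual potentials under reweighting. [OpenAI 2026] shows that $1/3$ is the sharp uniform Hölder exponent of the map in $L^2$ with respect to the Wasserstein distance. To our knowledge, the existence of the linear response has remained open even for bounded measurable densities, and for uniform targets on nonconvex domains, where $T$ may jump.

We answer this question with the method of [Christof and Wachsmuth 2020, Section 2 and Lemma 3.2]. There, a Lipschitz estimate provides weak-$\star$ accumulation points of the difference quotients. These points are identified by testing a rescaled inequality, which requires control of second-order difference quotients only on a dense set of directions. In the bang-bang example of that paper, the derivative is a measure on a switching surface. The jump set of $T$ plays the same role here. We obtain the following.

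1. The linear response and the second variation exist for **every** compactly supported target, which may be singular or have disconnected support (Theorem 4.4). One linear equation covers the smooth case, the finitely supported case and everything in between.
2. If both marginals have densities bounded above and away from zero on convex domains, then the map is Fréchet differentiable in $L^1$ (Corollary 5.1). No continuity of the densities and no smoothness of the boundaries is needed.
3. Smooth functions of $T$ are always dense in the natural energy space (Theorem 3.3). For general degenerate weights, density statements of this kind are false [Zhikov 1998].

In the classical regime, the earlier works give derivatives in stronger norms than ours.

Section 2 introduces the energy space and proves a compactness lemma. Section 3 contains the density theorem. In Section 4 we pass to the limit in the difference quotients and prove the main result. Section 5 gives three applications, and Section 6 lists what remains open.

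## 2 Setting and Preliminary Estimates

**Assumption 2.1 (Data).**

- $\Omega\subset\mathbb R^d$ is bounded, open and convex.
- $\rho$ is a probability density on $\Omega$ that lies between two positive constants.
- $\mu$ is a probability measure whose support $Y$ is contained in a closed ball $B$.

We identify densities with measures. Constants $C$ may depend on these data.

Let $\phi$ be the convex function on $\Omega$ with $\int\phi\,d\rho=0$ whose gradient $T$ pushes $\rho$ to $\mu$. Its *conjugate* is
$$\psi(y):=\sup_{x\in\Omega}\,(x\cdot y-\phi(x)),\qquad y\in\mathbb R^d.$$
Since $T\in Y$ a.e., we have $\phi(x)=\max_{y\in Y}(x\cdot y-\psi(y))$ on $\Omega$. This formula extends $\phi$ to a Lipschitz convex function on $\mathbb R^d$. Whenever we write $T(x)$, the point $x$ is a point of differentiability, and then $T(x)\in Y$. Define
$$G(x,y):=\phi(x)+\psi(y)-x\cdot y,\qquad R(x,z):=\phi(x+z)-\phi(x)-T(x)\cdot z .$$
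We have $G(x,y)\ge0$ if $x\in\Omega$ or $y\in Y$. For $x\in\Omega$, equality holds exactly when $y\in\partial\phi(x)$. The inequality $G(x+z,y)\ge0$ reads

$$z\cdot(y-T(x))\le G(x,y)+R(x,z)\qquad\text{if } y\in Y\text{ or }x+z\in\Omega.\tag{2.1}$$

Moreover, $0\le R(x,z)\le z\cdot(T(x+z)-T(x))$. On each line parallel to $z$, the function $z\cdot T$ is monotone and bounded by $C|z|$. Integrating over the lines that meet $\Omega$ gives

$$\int_\Omega R(x,z)\,dx\le C|z|^2\qquad\forall z\in\mathbb R^d.\tag{2.2}$$

Let $m$ be the finite measure $\Delta\phi$ restricted to the open set $\Omega$. Then $DT=D^2\phi=A\,m$ on $\Omega$, where $A(x)$ is symmetric, positive semidefinite and of trace one.

**Assumption 2.2 (Lebesgue Points).** The density $\rho$ has a Lebesgue point at $m$-a.e. $x\in\Omega$.

Both assumptions are in force from now on. We choose a Borel representative of $\rho$ that respects its bounds and equals the Lebesgue value wherever that exists.

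**Remark 2.3.**

(i) If $\rho$ is continuous, then Assumption 2.2 holds for every $\mu$.

(ii) If $T\in W^{1,1}(\Omega)$, then it holds for every $\rho$. This is the case when $\mu$ has a density between two positive constants on a bounded convex domain. Indeed, then $\phi\in W^{2,1}_{\rm loc}(\Omega)$ by [Caffarelli 1992; De Philippis and Figalli 2013], and $m$ is finite.

We use two standard facts. The set where $\dim\partial\phi\ge2$ is $\mathcal H^{d-1}$-null [Alberti et al. 1992], and derivatives of $BV$ functions vanish on such sets [Ambrosio et al. 2000, Lemma 3.76]. Hence, for $m$-a.e. $x$, the set $\partial\phi(x)$ is a segment $[T^-(x),T^+(x)]$, possibly a single point. Monotonicity gives

$$T(x+\tau x')\to T^\pm(x)\quad\text{as }\tau\searrow0,\qquad\text{if }\pm x'\cdot(T^+(x)-T^-(x))>0.\tag{2.3}$$

Thus $T^\pm$ are the traces of $T$ in the $BV$ sense. The second fact is the chain rule [Ambrosio et al. 2000, Theorem 3.96]. For $U\in C^1(\mathbb R^{2d})$, it states that

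$$D[U(\cdot,T)]=\nabla_xU(\cdot,T)\,dx+A\bar U\,m,\qquad \bar U(x):=\int_0^1\nabla_yU\big(x,(1-s)T^-(x)+sT^+(x)\big)\,ds.\tag{2.4}$$

**Definition 2.4 (Energy Space).** Let $H$ be the Hilbert space of Borel vector fields with finite norm, modulo fields of norm zero, for the inner product
$$\langle\xi,\eta\rangle:=\int_\Omega\rho\;A\xi\cdot\eta\,dm .$$
Let $W$ be the set of $f\in BV(\Omega)$ such that $Df=A\xi\,m$ for some $\xi\in H$. This $\xi$ is unique in $H$. We write $\nabla_Tf:=\xi$ and $\|f\|_W:=\|\xi\|_H$.

The Cauchy–Schwarz inequality gives $|Df|(\Omega)\le C\|f\|_W$. So $W/\mathbb R$ is a Hilbert space, and it embeds compactly into $L^1(\Omega)/\mathbb R$. If $\Sigma$ is the jump set of $T$ and $\zeta\in C^1(\mathbb R^d)$, then (2.4) yields
$$\|\zeta\circ T\|_W^2=\int_{\Omega\setminus\Sigma}\rho\,A\nabla\zeta(T)\cdot\nabla\zeta(T)\,dm+\int_\Sigma\rho\,\frac{(\zeta(T^+)-\zeta(T^-))^2}{|T^+-T^-|}\,d\mathcal H^{d-1}.$$
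The first term contains the classical linearized Monge–Ampère energy. The second extends the graph Laplacian of the finitely supported case.

**Lemma 2.5.** *If $B_{4r}(x)\subset\Omega$, then $\operatorname{diam}\partial\phi\big(\overline{B_r(x)}\big)\le C_d\,r^{1-d}\,m(B_{4r}(x))$.*

*Proof.* After translating and subtracting an affine function, we may assume $x=0$ and $\phi\ge\phi(0)=0$. Test $\Delta\phi$ with $\min\{1,(4-|x|/r)^+\}$. The radial derivative of $\phi$ is at least $\phi(x)/|x|\ge0$, so
$$m(B_{4r})\ge\frac1{4r^2}\int_{B_{4r}\setminus B_{3r}}\phi\,dx\ge \frac{c}{r^{2}}\int_{B_{4r}}\phi\,dx\ge c'\,r^{d-2}\sup_{B_{2r}}\phi .$$
The last step is Jensen's inequality. Every subgradient on $\overline{B_r}$ has length at most $r^{-1}\sup_{B_{2r}}\phi$. ∎

**Lemma 2.6 (Limits of Difference Quotients).**

*(i) Every measurable $S:\Omega\to Y$ satisfies $\|S-T\|_{L^1}^2\le C\int_\Omega G(x,S(x))\,dx$.*

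*(ii) Let $t_n\searrow0$, and let $S_n:\Omega\to\mathbb R^d$ be measurable with $\int_\Omega G(x,S_n(x))\,dx\le Et_n^2$. Then $(S_n-T)/t_n$ is eventually bounded in $L^1$ on each compact subset of $\Omega$. A subsequence converges, in duality with $C_c(\Omega)$, to a measure $A\eta\,m$ with $\|\eta\|_H^2\le CE$.*

*Proof.* Take $z=\pm re_i$ in (2.1) and use (2.2). This gives $r\|S-T\|_{L^1}\le C(\int G(x,S)\,dx+r^2)$ for all $r>0$. Optimizing in $r$ proves (i). The choice $r=t_n$ gives the local bound in (ii).

Pass to a subsequence such that $(S_n-T)/t_n\to\sigma$ and $t_n^{-2}G(\cdot,S_n)\to\lambda$ as measures on $\Omega$. Then $\lambda(\Omega)\le E$. For fixed $z$, the functions $t^{-2}R(\cdot,tz)$ converge to $\frac12(Az\cdot z)\,m$ in the sense of distributions. So (2.1) implies
$$z\cdot\sigma\le\lambda+\tfrac12(Az\cdot z)\,m\qquad\forall z\in\mathbb R^d .$$
Letting $|z|\to\infty$ on $m$-null sets shows that $\sigma\ll m$. For $m$-a.e. $x$, the densities with respect to $m$ satisfy the same inequality for all $z$. Hence $d\sigma/dm$ is orthogonal to $\ker A$, and it equals $A\eta$ for a Borel field $\eta$. The choice $z=\eta(x)$ gives $A\eta\cdot\eta\le2\,d\lambda/dm$. ∎

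## 3 A Dense Cone of Test Functions

We will be able to test the perturbed problem with the elements of the convex cone
$$\mathcal C:=\big\{\lambda\,(\zeta-\psi)\circ T\ \big|\ \lambda>0,\ \zeta\in C^\infty(\mathbb R^d)\text{ convex},\ \nabla\zeta(B)\subset\Omega\big\}.$$
If $k=(\zeta-\psi)\circ T$ and $U(x,y)=\zeta(y)-x\cdot y$, then $k=U(\cdot,T)+\phi$. By (2.4),

$$k\in W,\qquad\nabla_Tk=\bar U,\qquad|\bar U|\le\operatorname{diam}\Omega .\tag{3.1}$$

This section shows that $\mathcal C$ is dense in $W$. The statement is analogous to the polyhedricity condition of [Mignot 1976; Haraux 1977].

The first step rests on mixed volumes. These were used to construct Dirichlet forms for nonsmooth convex bodies in [Shenfeld and van Handel 2022].

**Lemma 3.1.** *Let $\phi_1$ be Lipschitz and convex on $\Omega$, let $\psi_1$ be its conjugate, and set $u:=\psi_1-\psi$. Then $u\circ T$ lies in the closure $\overline{\mathcal C}$ of $\mathcal C$ in $W$, and*
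$$\|u\circ T\|_W^2\le C\int_\Omega G(x,\nabla\phi_1(x))\,dx ,$$
*with $C$ independent of $\phi_1$.*

*Proof.* The function $u$ is bounded and Lipschitz. For $s\in[0,1]$ and $x\in\overline\Omega$, set
$$\phi_s(x):=\sup_{y\in\mathbb R^d}\big(x\cdot y-\psi(y)-su(y)\big),\qquad S_s:=\nabla\phi_s,\qquad p(s):=\int_\Omega\phi_s\,dx .$$
By convex duality, $\phi_s(x)$ is the minimum of $(1-s)\phi(x_0)+s\phi_1(x_1)$ over all $x_0,x_1\in\overline\Omega$ with $(1-s)x_0+sx_1=x$. For large $M$, the convex bodies
$$K_s:=\{(x,a)\mid x\in\overline\Omega,\ \phi_s(x)\le a\le M\}\subset\mathbb R^{d+1}$$
therefore satisfy $K_s=(1-s)K_0+sK_1$. By Minkowski's theorem [Schneider 2014, Theorem 5.1.7], their volume $M|\Omega|-p(s)$ is a polynomial in $s$ of degree at most $d+1$.

The supremum defining $\phi_s(x)$ is attained at $S_s(x)$. Thus
$$G(\cdot,S_s)=\phi-\phi_s-s\,u\circ S_s,\qquad \phi_{s'}\ge\phi_s-(s'-s)\,u\circ S_s\quad\forall s'\in[0,1].$$
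It follows that $p$ is convex, that $p'(s)=-\int u\circ S_s\,dx$ for $0<s<1$, and that $p'(1)\le-\int u\circ S_1\,dx$. The polynomial $r(s):=p(0)-p(s)+sp'(s)$ consequently satisfies
$$r(s)=\int_\Omega G(x,S_s)\,dx\quad(0<s<1),\qquad r(1)\le\int_\Omega G(x,\nabla\phi_1)\,dx .$$
We have $r(0)=r'(0)=0$ and $r'=sp''\ge0$. Since all norms on a finite-dimensional space are equivalent,
$$r(s)\le C_d\,s^2\max_{[0,1]}|r|=C_d\,s^2\,r(1).$$

So Lemma 2.6(ii) applies to $S_s$ as $s\searrow0$, with $E=C_d\,r(1)$. In particular, $S_s\to T$ in measure. From
$$-u\circ T\le(\phi_s-\phi)/s\le-u\circ S_s$$
we get $(\phi_s-\phi)/s\to-u\circ T$ in $L^1$. The gradient of this quotient is $(S_s-T)/s$. Hence $u\circ T\in W$, and the asserted bound holds.

Finally, let $\kappa_\varepsilon$ be a standard mollifier, fix $x_*\in\Omega$, and set $\zeta_\varepsilon(y):=(1-\varepsilon)(\psi_1*\kappa_\varepsilon)(y)+\varepsilon\,x_*\cdot y$. The functions $(\zeta_\varepsilon-\psi)\circ T$ belong to $\mathcal C$ and converge uniformly to $u\circ T$. They are bounded in $W$ by (3.1), so they also converge weakly in $W$. Mazur's lemma gives $u\circ T\in\overline{\mathcal C}$. ∎

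The next lemma is a form of displacement convexity along generalized geodesics [McCann 1997; Ambrosio et al. 2008, Chapter 9]. Let $\rho_0$ be the uniform probability measure on $\Omega$.

**Lemma 3.2.** *Let $\gamma\in C(\overline\Omega)$ satisfy $|\gamma|\le\frac12$ and $\int\gamma\,d\rho_0=0$. Set $\rho_1:=(1+\gamma)\rho_0$, and let $S$ be the Brenier map from $\rho_0$ to $\nu:=T_\#\rho_1$. There are random variables $X_0\sim\rho_0$ and $X_1\sim\rho_1$ with $S(X_0)=T(X_1)$ a.s. such that $X_s:=(1-s)X_0+sX_1$ satisfies*

$$\mathbb E\big[F(X_s)\,(1+\gamma(X_1))^{-s}\big]\le\int F\,d\rho_0\tag{3.2}$$

*for all $s\in[0,1]$ and all Borel functions $F\ge0$.*

*Proof.* Let $\nabla a_0$ and $\nabla a_1$ be the Brenier maps from $\nu_\varepsilon:=\nu*\kappa_\varepsilon$ to $\rho_0$ and $\rho_1$. By [McCann 1997, Theorem 4.4], the pointwise Hessians satisfy $\rho_i(\nabla a_i)\det\nabla^2a_i=\nu_\varepsilon$ on a set of full $\nu_\varepsilon$-measure. On this set, concavity of $\log\det$ shows that $a_s:=(1-s)a_0+sa_1$ satisfies
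$$\det\nabla^2a_s\ge|\Omega|\,\nu_\varepsilon\,(1+\gamma(\nabla a_1))^{-s}>0 .$$
The map $\nabla a_s$ is injective there and takes values in $\Omega$. The area formula gives
$$\int F(\nabla a_s)\,(1+\gamma(\nabla a_1))^{-s}\,d\nu_\varepsilon\le\int F\,d\rho_0 .$$
Along a sequence $\varepsilon\to0$, the laws of $(y,\nabla a_0(y),\nabla a_1(y))$ under $\nu_\varepsilon$ converge to the law of a triple $(Z,X_0,X_1)$. Optimal plans are stable under weak convergence [Villani 2009, Theorem 5.20], and they are unique here. Hence $Z=S(X_0)=T(X_1)$. The inequality passes to the limit for continuous $F\ge0$. It is then an inequality between two finite measures, so it holds for Borel $F\ge0$. ∎

We now argue by duality. Proving density in an energy space by means of optimal transport is an idea of [Ambrosio et al. 2013], where the setting is a metric measure space.

**Theorem 3.3 (Density).** *The cone $\mathcal C$ is dense in $W$. The same holds for $\{\zeta\circ T\mid\zeta\in C^\infty(\mathbb R^d)\}$. In particular, each $f\in W$ has the form $v\circ T$ with a unique $v\in L^1(\mu)$.*

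*Proof.* For $\ell\in(W/\mathbb R)^*$, define
$$N(\ell):=\sup\{-\ell(k)\mid k\in\overline{\mathcal C},\ \|k\|_W\le1\}.$$
We claim that

$$\|\ell\|\le C\,N(\ell).\tag{3.3}$$

This implies that no nonzero functional is nonnegative on $\mathcal C$, and so $\overline{\mathcal C}=W$.

Both sides of (3.3) are continuous in $\ell$. The functionals $\ell(f)=\int fg\,d\rho_0$ with $g\in C(\overline\Omega)$ and $\int g\,d\rho_0=0$ separate the points of the Hilbert space $W/\mathbb R$, so they are dense in its dual. It therefore suffices to treat one such $\ell$. Apply Lemma 3.2 with $\gamma=tg$ for small $t>0$.

*Step 1: The gap is of order $t^2$.* Write $S=\nabla\phi_1$ and define $u$ as in Lemma 3.1. Since $\phi_1\ge\phi-u\circ T$, we have
$$G(\cdot,S)=\phi-\phi_1-u\circ S\le u\circ T-u\circ S.$$
Using $S_\#\rho_0=T_\#\rho_1$ and Lemma 3.1, we find
$$\Gamma:=\int G(x,S)\,d\rho_0\le-t\,\ell(u\circ T)\le tN(\ell)\,\|u\circ T\|_W\le C\,tN(\ell)\sqrt\Gamma .$$
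Thus $\sqrt\Gamma\le C\,tN(\ell)$.

*Step 2: Increments along segments.* Let $f\in W$ and $\xi=\nabla_Tf$. On the convex set $\Omega_\varepsilon:=\{x\in\Omega\mid\operatorname{dist}(x,\partial\Omega)>\varepsilon\}$, let $f_\varepsilon$, $\phi_\varepsilon$ and $\alpha_\varepsilon$ be the mollifications of $f$, $\phi$ and $(A\xi\cdot\xi)\,m$. The Cauchy–Schwarz inequality gives

$$|\nabla f_\varepsilon\cdot z|^2\le\alpha_\varepsilon\;\nabla^2\phi_\varepsilon z\cdot z\quad\forall z\in\mathbb R^d,\qquad\int_{\Omega_\varepsilon}\alpha_\varepsilon\,dx\le C\|f\|_W^2 .\tag{3.4}$$

Consider the event $X_0,X_1\in\Omega_\varepsilon$, and put $z=X_1-X_0$. Then
$$\int_{1/2}^1\nabla^2\phi_\varepsilon(X_s)z\cdot z\,ds\le2\int_0^1s\,\nabla^2\phi_\varepsilon(X_s)z\cdot z\,ds=2\big(\phi_\varepsilon(X_0)-\phi_\varepsilon(X_1)+\nabla\phi_\varepsilon(X_1)\cdot z\big).$$
As $\varepsilon\to0$, the right-hand side converges boundedly and a.s. to $2G(X_0,T(X_1))=2G(X_0,S(X_0))$, which has expectation $2\Gamma$. By (3.2), the law of each $X_s$ is at most $2\rho_0$. Integrate $\nabla f_\varepsilon(X_s)\cdot z$ over $s\in[\frac12,1]$ and apply (3.4), the Cauchy–Schwarz inequality and Fatou's lemma. This gives

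$$\mathbb E\,|f(X_1)-f(X_{1/2})|\le C\|f\|_W\sqrt\Gamma\le C\,tN(\ell)\|f\|_W .\tag{3.5}$$

*Step 3: Conclusion.* For $M>0$, let $F:=\max\{f,-M\}+M\ge0$. Since $(1+a)^{-1/2}\ge1-a/2$, (3.2) gives
$$\mathbb E\big[F(X_{1/2})\big(1-\tfrac t2g(X_1)\big)\big]\le\int F\,d\rho_0 .$$
On the other hand,
$$\mathbb E\big[F(X_1)\big(1-\tfrac t2g(X_1)\big)\big]=\int F\,\big(1+\tfrac t2g-\tfrac{t^2}2g^2\big)\,d\rho_0 .$$
Subtract the first relation from the second. The increments of $F$ are bounded by those of $f$, so (3.5) applies. Divide by $t$, let $t\searrow0$, and then let $M\to\infty$. We obtain $\ell(f)\le CN(\ell)\|f\|_W$, which is (3.3).

The approximation at the end of the proof of Lemma 3.1, with $\psi_1=\psi$, shows that $\psi\circ T$ is a weak limit in $W$ of smooth functions of $T$. This gives the second claim. The third follows because $v\mapsto v\circ T$ is an isometry from $L^1(\mu)$ into $L^1(\rho)$. ∎

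## 4 Sensitivity Analysis of the Transport Problem

We first estimate second-order difference quotients of the dual objective. Convexity of the test function in $y$ is what controls the jumps of $T$.

**Lemma 4.1.** *Let $U\in C^1(\mathbb R^{2d})$ be convex in $y$ on $\Omega\times B$. Let $0\le\chi\in C_c(\Omega)$ and $\xi\in C_c(\Omega)^d$, and set*
$$V(x,y):=\chi(x)\rho(x)U(x,y)-\xi(x)\cdot y,\qquad\bar V:=\chi\rho\bar U-\xi .$$
*Suppose that $|\nabla_yV|\le L$ on $\Omega\times B$ for some $L>0$. Then the functions*
$$Q_\tau(x):=\tau^{-2}\max_{y\in Y}\big\{\tau\big(V(x,y)-V(x,T(x))\big)-G(x,y)\big\}\ge0$$
*satisfy*
$$\limsup_{\tau\searrow0}\int_\Omega Q_\tau\,dx\le C(d,L)\int_\Omega|\bar V|^{1/d}\,dm .$$

*Proof.* The functions $Q_\tau$ vanish outside a fixed compact subset of $\Omega$. Let $y$ be a maximizer at $x$. By the mean value theorem,
$$V(x,y)-V(x,T(x))=a\cdot(y-T(x)),$$
where $a$ is a value of $\nabla_yV(x,\cdot)$ on $[T(x),y]$. For small $\tau$, (2.1) and Lemma 2.5 give

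$$Q_\tau(x)\le\tau^{-2}R(x,\tau a)\le C|a|\,\tau^{-d}\,m(B_{4L\tau}(x)).\tag{4.1}$$

Hence $\omega_\tau(x):=\tau^dQ_\tau(x)/m(B_{4L\tau}(x))$ is uniformly bounded. Here we set $0/0:=0$ and extend $\omega_\tau$ by zero. By Fubini's theorem,

$$\int_\Omega Q_\tau\,dx=\int_\Omega\int_{|x'|<4L}\omega_\tau(x_0+\tau x')\,dx'\,dm(x_0).\tag{4.2}$$

Fix a Lebesgue point $x_0$ of $\rho$ with $\partial\phi(x_0)=[T^-,T^+]$. This covers $m$-a.e. point. Every sequence $\tau\searrow0$ has a subsequence along which $\rho(x_0+\tau x')\to\rho(x_0)$ for a.e. $x'$. Fix such an $x'$ and write $x=x_0+\tau x'$. Then $V(x,\cdot)\to V(x_0,\cdot)$ in $C^1(B)$. Since $Q_\tau\ge0$, the maximizers satisfy $G(x,y)=O(\tau)$. So all their accumulation points lie in $[T^-,T^+]$.

If $T^-=T^+$, then $a\to\bar V(x_0)$, and (4.1) gives $\limsup\omega_\tau(x)\le C|\bar V(x_0)|$.

If $T^-\ne T^+$, then by (2.3), for a.e. $x'$, the point $T(x)$ converges to an endpoint of the segment. The convex function $V(x_0,\cdot)$ attains its maximum over the segment at an endpoint. Therefore
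$$\limsup\tau Q_\tau(x)\le|V(x_0,T^+)-V(x_0,T^-)|\le|\bar V(x_0)|\,|T^+-T^-| .$$
With $\delta:=4L-|x'|$, Lemma 2.5 also gives
$$m(B_{4L\tau}(x))\ge m(B_{\delta\tau}(x_0))\ge c\,(\delta\tau)^{d-1}|T^+-T^-| .$$

In both cases,
$$\limsup\omega_\tau(x_0+\tau x')\le C\min\{1,\ |\bar V(x_0)|\,\delta^{1-d}\}\le C\,|\bar V(x_0)|^{1/d}\,\delta^{-(d-1)/d}.$$
The right-hand side is integrable over $|x'|<4L$. Two applications of the reverse Fatou lemma in (4.2) finish the proof. ∎

**Lemma 4.2 (One-Sided Chain Rule).** *Let $t_n\searrow0$ and $S_n:\Omega\to Y$ satisfy $\int_\Omega G(x,S_n)\,dx\le Et_n^2$ and $(S_n-T)/t_n\overset\star\rightharpoonup A\eta\,m$ with $\eta\in H$. Let $U\in C^1(\mathbb R^{2d})$ be convex in $y$ on $\Omega\times B$. Suppose that $x+\nabla_yU(x,y)$ stays in a compact subset of $\Omega$ for $(x,y)\in\Omega\times B$. Then*
$$\limsup_{n\to\infty}\frac1{t_n}\int\big(U(x,S_n)-U(x,T)\big)\,d\rho\le\langle\bar U,\eta\rangle .$$

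*Proof.* Let $\chi$, $\xi$ and $V$ be as in Lemma 4.1, with $\chi\le1$. Fix $M>0$ and set $\tau=Mt_n$. We decompose
$$\rho U=\xi\cdot y+V+(1-\chi)\rho U .$$
The first summand contributes $\int\xi\cdot A\eta\,dm$ in the limit. For the second, the definition of $Q_\tau$ gives
$$\frac{V(x,S_n)-V(x,T)}{t_n}\le\frac{G(x,S_n)}{Mt_n^2}+MQ_\tau(x).$$

For the third, choose $z_1,\dots,z_N\in\Omega$ whose convex hull contains all the points $x+\nabla_yU(x,y)$. The mean value theorem and (2.1) give
$$\frac{U(x,S_n)-U(x,T)}{t_n}\le\max_i\frac{(z_i-x)\cdot(S_n-T)}{t_n}\le\frac{G(x,S_n)}{Mt_n^2}+\frac M{\tau^2}\sum_iR\big(x,\tau(z_i-x)\big).$$
The homotheties $\Theta_s(x):=x+s(z_i-x)$, $0\le s<1$, map $\Omega$ into itself. For $0\le F\in C_c(\Omega)$, Taylor's formula and mollification of $\phi$ yield
$$\int_\Omega F(x)\,R\big(x,\tau(z_i-x)\big)\,dx\le C\tau\int_0^\tau(1-s)^{-d}\int_\Omega F\circ\Theta_s^{-1}\,dm\,ds .$$
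By monotone convergence, this also holds for $F=(1-\chi)\mathbf 1_\Omega$. Since $\chi\circ\Theta_s^{-1}\to\chi$ uniformly as $s\searrow0$,
$$\limsup_{\tau\searrow0}\tau^{-2}\int_\Omega(1-\chi)\,R\big(x,\tau(z_i-x)\big)\,dx\le C\int(1-\chi)\,dm .$$

By Lemma 4.1, the upper limit in the statement is therefore at most
$$\int\xi\cdot A\eta\,dm+\frac{CE}M+C(d,L)\,M\int|\chi\rho\bar U-\xi|^{1/d}\,dm+CNM\int(1-\chi)\,dm .$$
Let $\chi\to1$ and $\xi\to\rho\bar U$, boundedly and $m$-a.e. The constant $L$ can be kept fixed in this process. Then let $M\to\infty$. ∎

We turn to problem (1.1). Let $P$ be the space of triples $q=(g,h,b)$ with
$$g\in L^\infty(\Omega),\quad h\in L^\infty(\mu),\quad b\in W^{2,\infty}(\mathbb R^{2d}),\quad\int g\,d\rho=\int h\,d\mu=0,$$
normed by $\|q\|:=\|g\|_\infty+\|h\|_\infty+\|b\|_\infty+\|\nabla b\|_\infty+\operatorname{Lip}(\nabla b)$. For $\|q\|\le\frac12$, set $\rho_q:=(1+g)\rho$ and $\mu_q:=(1+h)\mu$, and let $J(q)$ be the optimal value of (1.1).

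Kantorovich duality [Villani 2009, Theorem 5.10] provides $\psi_q\in C(Y)$ such that
$$\phi_q(x):=\max_{y\in Y}\big(x\cdot y+b(x,y)-\psi_q(y)\big)$$
satisfies $J(q)=\int\phi_q\,d\rho_q+\int\psi_q\,d\mu_q$. The function $\phi_q$ is Lipschitz. Where it is differentiable, each maximizer satisfies $\nabla\phi_q(x)=y+\nabla_xb(x,y)$, and this equation determines $y$. So the optimal plan is unique and is induced by a map $T_q:\Omega\to Y$. The normalization $\int\phi_q\,d\rho=0$ makes both potentials unique.

The marginal constraints give, for all $u\in C(Y)$,

$$\frac1t\int(u\circ T_{tq}-u\circ T)\,d\rho_{tq}=\int(u\circ T)\,(h\circ T-g)\,d\rho .\tag{4.3}$$

**Lemma 4.3 (Lipschitz Estimate).** *There are $C,t_0>0$ such that, for $\|q\|\le1$ and $0<t<t_0$, the quotients $w:=(\phi_{tq}-\phi)/t$ and $v:=(\psi_{tq}-\psi)/t$ satisfy*
$$\frac1{t^2}\int_\Omega G(x,T_{tq})\,dx+\frac1t\|T_{tq}-T\|_{L^1}+\|w\|_{W^{1,1}}+\frac1t\|w+v\circ T-b(\cdot,T)\|_{L^1}\le C .$$

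*Proof.* The definition of $\phi_{tq}$ gives
$$e:=t\big(w+v\circ T-b(\cdot,T)\big)\ge0,\qquad G(\cdot,T_{tq})=-t\big(w+v\circ T_{tq}-b(\cdot,T_{tq})\big).$$
Add these expressions and use (4.3):

$$E:=\frac1{t^2}\int\big(e+G(x,T_{tq})\big)\,d\rho_{tq}=-\int(v\circ T)(h\circ T-g)\,d\rho+\frac1t\int\big(b(x,T_{tq})-b(x,T)\big)\,d\rho_{tq}.\tag{4.4}$$

By Lemma 2.6(i), $\|T_{tq}-T\|_{L^1}\le Ct\sqrt E$. Also,

$$\nabla w=\frac{T_{tq}-T}t+\nabla_xb(\cdot,T_{tq}).\tag{4.5}$$

Poincaré's inequality gives $\|w\|_{W^{1,1}}\le C(1+\sqrt E)$. The definition of $e$ then gives $\|v\circ T\|_{L^1}\le C(1+\sqrt E+tE)$. Inserting these bounds into (4.4), we obtain $E\le C(1+\sqrt E+tE)$. So $E$ is bounded for small $t$, and all the claims follow. ∎

The linear response is described by the following problem. Given $q\in P$, find $f_q\in W$ with $\int f_q\,d\rho=\int b(x,T)\,d\rho$ and

$$\langle\bar b-\nabla_Tf_q,\nabla_Tk\rangle=\int k\,(h\circ T-g)\,d\rho\qquad\forall k\in W.\tag{4.6}$$

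By the Riesz representation theorem, (4.6) has a unique solution, which depends linearly and boundedly on $q$. We set $\eta_q:=\bar b-\nabla_Tf_q$. By Theorem 3.3, we can write $f_q=v_q\circ T$.

**Theorem 4.4 (Linear Response and Second Variation).** *Let Assumptions 2.1 and 2.2 hold. As $q=(g,h,b)\to0$ in $P$, the following statements are true.*

*(i) The potentials are Fréchet differentiable:*
$$\|\phi_q-\phi-b(\cdot,T)+f_q\|_{L^1(\Omega)}+\|\psi_q-\psi-v_q\|_{L^1(\mu)}=o(\|q\|).$$

*(ii) The measures $\|q\|^{-1}\big((T_q-T)\,dx-A\eta_q\,m\big)$ converge weakly-$\star$ to zero in $\mathcal M(\Omega)^d$. For every $\Phi\in C^1(\mathbb R^{2d})$,*
$$\int\big(\Phi(x,T_q)-\Phi(x,T)\big)\,d\rho=\langle\bar\Phi,\eta_q\rangle+o(\|q\|).$$

*(iii) The optimal value has the second-order expansion*
$$J(q)=\int\big(\phi+b(\cdot,T)\big)\,d\rho_q+\int\psi\,d\mu_q+\tfrac12\|\bar b\|_H^2-\tfrac12\|f_q\|_W^2+o(\|q\|^2).$$

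*(iv) We have $\int G(x,T_q)\,d\rho=\frac12\|\eta_q\|_H^2+o(\|q\|^2)$.*

*Proof.* It suffices to prove each claim along a subsequence of an arbitrary sequence $t_nq_n$ with $t_n\searrow0$ and $\|q_n\|=1$. We may thus assume that $g_n\to g$ and $h_n\to h$ weakly-$\star$ in $L^\infty$, and that $b_n\to b$ in $C^1_{\rm loc}$, where $q=(g,h,b)\in P$.

The solutions $f_{q_n}$ of (4.6) converge to $f_q$ weakly in $W$ and strongly in $L^1$. Testing with $k=f_{q_n}$ shows that their norms converge. Hence $\eta_{q_n}\to\eta_q$ in $H$, and we may replace $q_n$ by $q$ in the rescaled linear and quadratic terms. Write $T_n:=T_{t_nq_n}$, and let $w_n$ and $v_n$ be the quotients from Lemma 4.3.

*Step 1: Accumulation points.* By Lemmas 4.3 and 2.6, along a subsequence,
$$\frac{T_n-T}{t_n}\overset\star\rightharpoonup A\eta\,m,\qquad w_n\to w\ \text{ in }L^1,\qquad v_n\circ T\to f:=b(\cdot,T)-w\ \text{ in }L^1,$$
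with $\eta\in H$ and $\int w\,d\rho=0$. From (4.5) we get $Dw=A\eta\,m+\nabla_xb(\cdot,T)\,dx$. By (2.4), $Df=A(\bar b-\eta)\,m$. So $f\in W$ and $\eta=\bar b-\nabla_Tf$.

*Step 2: Identification.* Let $k=(\zeta-\psi)\circ T\in\mathcal C$, and set $u=\zeta-\psi$ and $U(x,y)=\zeta(y)-x\cdot y$. Then
$$U(x,T_n)-U(x,T)=u\circ T_n-u\circ T+G(x,T_n).$$
By (4.3) and Lemma 4.3,

$$\lim_{n\to\infty}\frac1{t_n}\int\big(U(x,T_n)-U(x,T)\big)\,d\rho=\int k\,(h\circ T-g)\,d\rho .\tag{4.7}$$

Here, replacing $\rho_{t_nq_n}$ by $\rho$ costs only $O(\|T_n-T\|_{L^1})$. Lemma 4.2 and (3.1) now give the variational inequality
$$\int k\,(h\circ T-g)\,d\rho\le\langle\eta,\nabla_Tk\rangle\qquad\forall k\in\mathcal C .$$
By Theorem 3.3, it extends to all $k\in W$, and so it is an equality. Thus $f=f_q$ and $\eta=\eta_q$. Since the limit is unique, the convergences in Step 1 hold for the whole sequence. This proves (i) and the first part of (ii).

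*Step 3: The chain rule.* Let $\Phi$ be smooth. Take $\zeta(y)=x_*\cdot y+\frac\delta2|y|^2$ with $x_*\in\Omega$ and $\delta>0$ small, and define $U$ as in Step 2. For small $\varepsilon>0$, both functions $U\pm\varepsilon\Phi$ satisfy the hypotheses of Lemma 4.2. The limit in (4.7) is now known to equal $\langle\bar U,\eta_q\rangle$. Subtracting it, we obtain

$$\lim_{n\to\infty}\frac1{t_n}\int\big(\Phi(x,T_n)-\Phi(x,T)\big)\,d\rho=\langle\bar\Phi,\eta_q\rangle .\tag{4.8}$$

The quotients and their limit are bounded by $C\sup_{\Omega\times B}|\nabla_y\Phi|$. So (4.8) holds for all $\Phi\in C^1$, and also with a sequence $\Phi_n\to\Phi$ in $C^1_{\rm loc}$ on the left. This completes the proof of (ii).

*Step 4: The value.* Fix $n$. Using $\psi_{sq_n}$ as a dual competitor for the parameter $s'q_n$ gives an upper bound for $J(s'q_n)$, with equality at $s'=s$. This bound is Lipschitz in $s'$, uniformly in $s$. Since the maximizer $y$ is unique for a.e. $x$, the bound is differentiable at $s'=s$, with derivative
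$$\Lambda_n(s):=\int\phi_{sq_n}g_n\,d\rho+\int\psi_{sq_n}h_n\,d\mu+\int b_n(x,T_{sq_n})\,d\rho_{sq_n}.$$
Hence $s\mapsto J(sq_n)$ is Lipschitz and has derivative $\Lambda_n$ a.e. Consequently,
$$\frac{J(t_nq_n)-J(0)-t_n\Lambda_n(0)}{t_n^2}=\int_0^1s\,\frac{\Lambda_n(st_n)-\Lambda_n(0)}{st_n}\,ds .$$
The quotient under the integral is bounded by Lemma 4.3. For fixed $s>0$, Steps 1–3 apply with $st_n$ in place of $t_n$. They show that the quotient converges to
$$2\int b(x,T)\,g\,d\rho+\int f_q\,(h\circ T-g)\,d\rho+\langle\bar b,\eta_q\rangle .$$
By (4.6), the last two terms add up to $\langle\eta_q,\bar b+\nabla_Tf_q\rangle=\|\bar b\|_H^2-\|f_q\|_W^2$. Dominated convergence proves (iii).

Finally, the definition of $G$ gives
$$J(t_nq_n)=\int\big(\phi+t_nb_n(\cdot,T_n)-G(\cdot,T_n)\big)\,d\rho_{t_nq_n}+\int\psi\,d\mu_{t_nq_n}.$$
Comparing this with (iii) and using (4.8), we find
$$t_n^{-2}\int G(x,T_n)\,d\rho\to\langle\bar b,\eta_q\rangle-\tfrac12\|\bar b\|_H^2+\tfrac12\|\bar b-\eta_q\|_H^2=\tfrac12\|\eta_q\|_H^2 .$$
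This is (iv). ∎

**Remark 4.5.** The hypotheses cannot simply be dropped. In (i) and (ii) below, $\mu=\frac12(\delta_{-e_1}+\delta_{e_1})$ and $q=(0,h,0)$ with $h(y)=-y_1$. Then $\phi_{tq}(x)=|x_1-a_t|+\text{const}$ for some $a_t\in\mathbb R$.

(i) Let $\Omega=(-1,1)$ and $\rho(x)=c\,(2+\sin\log|x|)$. Only Assumption 2.2 fails. For $t>0$,
$$t/2=c\,a_t\big(2+\tfrac12(\sin\log a_t-\cos\log a_t)\big).$$
So $a_t/t$ has no limit, and not even a one-sided derivative exists.

(ii) Let $\rho$ be uniform on the nonconvex set $([-2,0]\times[0,1])\cup([0,1]\times[0,2])$. Then $a_t=t$ for $t>0$ and $a_t=2t$ for $t<0$, so the response is not linear.

(iii) Whenever $A\eta_q\,m$ has a singular part, as it does for a moving jump, the difference quotients of the map cannot converge in $L^1$.

## 5 Three Applications

### 5.1 Bounded Measurable Densities

If $DT$ has no singular part, then the map is differentiable in norm.

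**Corollary 5.1.** *Let Assumption 2.1 hold and suppose that $T\in W^{1,1}(\Omega)$. This is the case if $\mu$ has a density between two positive constants on a bounded convex domain. Then*
$$\|T_q-T-(\nabla T)\,\eta_q\|_{L^1(\Omega)}=o(\|q\|)\qquad\text{as }q\to0\text{ in }P.$$

*Proof.* Assumption 2.2 holds by Remark 2.3. We use the sequences from the proof of Theorem 4.4 and set $\sigma_n:=(T_n-T)/t_n$. Fix $\delta\in(0,1)$ and $\xi\in C_c^1(\Omega)^d$ with support $K$. Let $s_n(x)\in\{-1,1\}^d$ be the vector of signs of $\sigma_n-(\nabla T)\xi$, and put $z_n:=\xi+\delta s_n$. By (2.1),

$$z_n\cdot\sigma_n\le t_n^{-2}G(x,T_n)+t_n^{-2}R(x,t_nz_n).\tag{5.1}$$

For each $L>0$, Alexandrov's theorem gives
$$\sup_{|z|\le L}\big|t^{-2}R(x,tz)-\tfrac12\nabla T(x)z\cdot z\big|\to0\quad\text{for a.e. }x .$$
By Lemma 2.5, $t^{-2}R(x,tz)\le Ct^{-d}m(B_{4Lt}(x))$ on $K$ for $|z|\le L$ and small $t$. This majorant converges in $L^1(K)$. So the displayed convergence also holds in $L^1(K)$.

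Outside $K$, we apply (2.2) to each of the $2^d$ possible values of $t_n\delta s_n$. Together, this gives
$$t_n^{-2}\int R(x,t_nz_n)\,d\rho\le\tfrac12\|\xi\|_H^2+\delta\int s_n\cdot(\nabla T)\xi\,d\rho+C\delta^2+o(1).$$
Integrate (5.1), and use Theorem 4.4(iv) and (4.8) with $\Phi=\xi(x)\cdot y$. We obtain
$$\delta\,\limsup_{n\to\infty}\int|\sigma_n-(\nabla T)\xi|\,d\rho\le\tfrac12\|\eta_q-\xi\|_H^2+C\delta^2 .$$
Let $\xi\to\eta_q$ in $H$, and then let $\delta\searrow0$. ∎

### 5.2 The Hessian of the Squared Wasserstein Distance

When a target moves along a smooth vector field, the Brenier map may be only $\frac12$-Hölder continuous in $L^2$ [Gigli 2011]. The squared distance nevertheless has a second-order expansion.

**Corollary 5.2.** *Let Assumptions 2.1 and 2.2 hold. For $\theta\in W^{2,\infty}(\mathbb R^d)^d$, set $b(x,y):=x\cdot\theta(y)$. As $\theta\to0$,*
$$\begin{aligned}\mathsf W_2^2\big(\rho,(\mathrm{id}+\theta)_\#\mu\big)={}&\mathsf W_2^2(\rho,\mu)+2\int(T-x)\cdot\theta(T)\,d\rho\\&+\int|\theta|^2\,d\mu-\min_{f\in W}\|\bar b-\nabla_Tf\|_H^2+o\big(\|\theta\|_{W^{2,\infty}}^2\big).\end{aligned}$$

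*Proof.* Multiply $b$ by a fixed cutoff function in $x$ that equals one near $\overline\Omega$. Then $q=(0,0,b)\in P$. For small $\theta$, the map $\mathrm{id}+\theta$ is injective, so the left-hand side equals
$$\int|x|^2\,d\rho+\int|y+\theta(y)|^2\,d\mu-2J(q).$$
By (4.6), $\nabla_Tf_q$ is the orthogonal projection of $\bar b$ onto $\nabla_TW$. So $\|\bar b\|_H^2-\|f_q\|_W^2$ is the stated minimum. Now apply Theorem 4.4(iii). ∎

### 5.3 Square-Integrable Perturbations of the Target

The Lipschitz estimate of [Delalande and Mérigot 2023] measures reweightings and dual potentials in $L^2(\mu)$. We show that the potential is differentiable in these norms.

**Lemma 5.3.** *Every $f\in W$ with $\int_\Omega f\,dx=0$ satisfies $\|f\|_{L^{2d/(d-1)}}\le C\|f\|_W$. For $d=1$, the exponent is $\infty$.*

*Proof.* Let $\Omega'=x_*+\lambda(\Omega-x_*)$ with $x_*\in\Omega$ and $\frac12<\lambda<1$. In the notation of (3.4), let $F$ be $f_\varepsilon$ minus its median on $\Omega'$, and set $I:=\int_{\Omega'}|F||\nabla F|\,dx$. The Poincaré–Sobolev and trace inequalities, applied to $F|F|$, give
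$$\|F^2\|_{L^{d/(d-1)}(\Omega')}+\|F^2\|_{L^1(\partial\Omega')}\le CI .$$
Since $\nabla\phi_\varepsilon$ is uniformly bounded, integration by parts yields $\int_{\Omega'}F^2\Delta\phi_\varepsilon\,dx\le CI$. By (3.4), $|\nabla F|^2\le\alpha_\varepsilon\Delta\phi_\varepsilon$. Hence $I^2\le C\|f\|_W^2\,I$. Let $\varepsilon\searrow0$ and then $\lambda\nearrow1$. ∎

Thus (4.6), with $g=0$ and $b=0$, has a unique solution $f_h=v_h\circ T$ for every $h\in L^2(\mu)$ with mean zero.

**Theorem 5.4.** *Let Assumptions 2.1 and 2.2 hold. For $h\in L^2(\mu)$ with $h\ge-1$ and $\int h\,d\mu=0$, let $\psi_h$ be the conjugate of the normalized Brenier potential from $\rho$ to $(1+h)\mu$. As $h\to0$ in $L^2(\mu)$,*
$$\|\psi_h-\psi-v_h\|_{L^2(\mu)}=o\big(\|h\|_{L^2(\mu)}\big)$$
*and*
$$\mathsf W_2^2\big(\rho,(1+h)\mu\big)=\mathsf W_2^2(\rho,\mu)+\int(|y|^2-2\psi)\,h\,d\mu+\|f_h\|_W^2+o\big(\|h\|_{L^2(\mu)}^2\big).$$

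*Proof.* Consider perturbations $t_nh_n$ with $\|h_n\|_{L^2(\mu)}=1$ and $h_n\rightharpoonup h$. Identity (4.4) remains valid. Together with Lemmas 5.3 and 3.1, it gives
$$E=-\int v_nh_n\,d\mu\le C\|v_n\circ T\|_W\le C\sqrt E .$$
So $E$ is bounded, the conclusions of Lemma 4.3 hold, and $v_n\circ T$ is bounded in $L^{2d/(d-1)}$. Steps 1 and 2 of the proof of Theorem 4.4 apply without change and give $v_n\circ T\to f_h$ in $L^1$. By interpolation, the convergence holds in $L^2$. For the same reason, $f_{h_n}\to f_h$ in $L^2$, and then in $W$ by (4.6). This proves the first claim. The second follows as in Step 4, with $\Lambda_n(s)=\int\psi_{sh_n}h_n\,d\mu$. ∎

## 6 Concluding Remarks

For a continuous source density bounded above and away from zero on a bounded convex domain, linear response and second variation in quadratic optimal transport require no regularity of the compactly supported target or of the transport map. The linear problem (4.6) determines all the derivatives, and Theorem 3.3 shows that its energy space is the closure of the smooth functions of $T$.

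We have not shown that the derivative depends continuously on the base point. Sources with unbounded support are also not covered. Neither are perturbations that cannot be written as a reweighting followed by a smooth deformation, such as empirical approximations of a nonatomic target.
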